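\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Burling graphs in graphs with large chromatic number\\ and no induced wheel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-wheel is formed by an induced cycle of length at least four and one more vertex that has $k$ or more neighbours on it. Davies showed that Burling graphs, which are triangle-free and have unbounded chromatic number, have no induced $3$-wheel. We prove the converse: for each $k$, every graph with no induced $k$-wheel and sufficiently large chromatic number contains a large clique or a large induced Burling graph. This proves a conjecture of Abrishami et al., the conjecture of Davies on graphs with no induced $k$-fan, and the conjecture of Aboulker and Bousquet on cycles with exactly $k$ chords.
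\end{abstract}

\section{Introduction}

A \emph{hole} is an induced cycle of length at least four. For $k\ge3$, a \emph{$k$-wheel} is formed by a hole and one more vertex that has $k$ or more neighbours in it, and a \emph{wheel} is a $3$-wheel. A class of graphs is \emph{$\chi$-bounded} if the chromatic number of its members is at most some function of their clique number.

Burling~\cite{Burling} constructed triangle-free graphs $B_1,B_2,\dots$ with $\chi(B_r)=r$. Davies~\cite{Davies} proved that none of them has an induced wheel. This was found independently by Scott and Seymour, and another proof is in~\cite{PT}. Graphs with no induced $k$-wheel are therefore not $\chi$-bounded, which settled questions from~\cite{Trotignon,survey} in the negative. We show that Burling graphs are the only obstruction.

\begin{theorem}\label{main}
For all positive integers $k\ge3$, $\kappa$ and $r$ there is a $c$ such that every graph with no induced $k$-wheel and with chromatic number greater than $c$ contains $K_{\kappa+1}$ or $B_r$ as an induced subgraph.
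\end{theorem}

The case $k=3$ was conjectured by Abrishami, Bria\'nski, Davies, Du, Masa\v{r}\'ikov\'a, Rz\k{a}\.zewski and Walczak~\cite[Section~8]{ABD}. Theorem~\ref{main} turns Davies's theorem into a characterisation.

\begin{corollary}\label{char}
Let $k\ge3$ and let $\mathcal H$ be a set of graphs. The class of graphs with no induced $k$-wheel and no induced member of $\mathcal H$ is $\chi$-bounded if and only if some member of $\mathcal H$ is an induced subgraph of a Burling graph.
\end{corollary}

The case where $\mathcal H$ consists of a biclique is due to Scott and Seymour (see~\cite{Davies}), following partial results of Bousquet and Thomass\'e~\cite{BT}.

A \emph{$k$-fan} is formed by an induced path and one more vertex that has $k$ or more neighbours in it. The next statement was conjectured by Davies~\cite{Davies}. For $k\le3$ it follows from a theorem of Trotignon and Vu\v{s}kovi\'c~\cite{TV}.

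\begin{corollary}\label{fan}
Graphs with no induced $k$-fan form a $\chi$-bounded class for each $k\ge1$.
\end{corollary}

Every $(k+2)$-fan has a cycle with exactly $k$ chords, so we also obtain a conjecture of Aboulker and Bousquet~\cite{AB}. It was known for $k\le3$~\cite{TV,AB}, and Lee, Letzter and Pokrovskiy~\cite{LLP} proved it for $k\ge10^{14}$ and for $k$ of the form $\ell(\ell-2)$.

\begin{corollary}\label{chords}
Graphs in which no cycle has exactly $k$ chords form a $\chi$-bounded class for each $k\ge1$.
\end{corollary}

Most of the work goes into the following local statement. Write $\chi^\rho(G)$ for the largest chromatic number of a ball of radius $\rho$ in $G$.

\begin{theorem}\label{control}
For each $k\ge3$ there is a function $f$ such that $\chi(G)\le f(\chi^2(G))$ for every graph $G$ with no induced $k$-wheel.
\end{theorem}

In particular, graphs with no induced $k$-wheel and no cycle of length three or five have bounded chromatic number. Burling graphs show that the radius cannot be lowered to one, and that excluding triangles is not enough.

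The first theorems in which Burling graphs are the only obstruction to $\chi$-boundedness appeared in~\cite{ABD}, and we use two results from that paper to pass from Theorem~\ref{control} to Theorem~\ref{main}. Walczak~\cite{Walczak} recently presented the analogues of Theorems~\ref{main} and~\ref{control} for graphs with no induced subdivision of a fixed graph. These do not cover our class, since the $1$-subdivision of any graph has no induced wheel.

As in Scott~\cite{Scott} and Chudnovsky, Scott and Seymour~\cite{CSS}, we first prove Theorem~\ref{control} with a large radius and then reduce the radius. Lemma~\ref{link} adapts a construction of Hickingbotham, Illingworth, Micek and Walczak~\cite{HIMW}, in the form given in~\cite{Walczak}. We also borrow the path argument of Gy\'arf\'as~\cite{Gyarfas}, deferred acceptance~\cite{GS}, and top trading cycles~\cite{ShS}.

\section{The proof}

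We begin with notation. Graphs are finite and simple, and we identify an induced subgraph with its vertex set. We write $N^r[X]$ for the set of vertices at distance at most $r$ from $X$, and put $N[X]=N^1[X]$ and $N(X)=N[X]\setminus X$. Two sets of vertices \emph{touch} if they meet or are joined by an edge. Otherwise they are \emph{anticomplete}.

A \emph{linkage} is a union of $k$ pairwise anticomplete induced paths. It has $2k$ \emph{ends}, where the vertex of a one-vertex path counts as two ends. A linkage is \emph{short} if each of its paths has at most three vertices, and it \emph{closes} if some hole contains it.

Until Section~\ref{last}, we fix $k\ge3$ and a graph $G$ with no induced $k$-wheel and with $\chi^1(G)\le\tau$. Thus $G$ has no clique of size $\tau+1$, and no vertex has $k$ neighbours in a hole. A quantity is \emph{bounded} if it is at most a function of $k$, $\tau$ and the numerical parameters of the statement at hand. We often use that a digraph with out-degrees at most $d$ can be partitioned into $2d+1$ independent sets, where loops are ignored.

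We need the $(p,q)$-theorem of Matou\v{s}ek, in dual form, and a theorem of Scott and Seymour.

\begin{theorem}[\cite{Matousek}]\label{pq}
For every $d$ there is a $q$, and for every $d$ and $p$ there is an $m$, with the following property. Let $\mathcal F$ be a set family of VC-dimension at most $d$ whose union is a finite set $X$. Then either $X$ is covered by at most $m$ members of $\mathcal F$, or there are $p$ elements of $X$ of which each member of $\mathcal F$ contains fewer than $q$.
\end{theorem}

\begin{theorem}[\cite{rainbow}]\label{rainbow}
For all $\kappa$ and $\lambda$, every properly coloured graph with clique number at most $\kappa$ and sufficiently large chromatic number has an induced path on $\lambda$ vertices whose colours are all different.
\end{theorem}

A hereditary class in which closed neighbourhoods have unbounded VC-dimension contains all bipartite graphs, all co-bipartite graphs or all split graphs~\cite{BLLPT}. Some $k$-wheels are bipartite, so the closed neighbourhoods of $G$ have bounded VC-dimension. By the Sauer--Shelah lemma, the same is true of two other families: the intersections of boundedly many neighbourhoods, and, for a collection of vertex sets of bounded size, the subcollections touched by single vertices. We apply Theorem~\ref{pq} only to these three kinds of family.

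The \emph{span} of a non-empty set of vertices of a path is the smallest subpath containing it.

\begin{lemma}\label{spans}
For all $d$ and $m$ there is an $n$ such that, given $n$ disjoint non-empty sets of at most $d$ vertices of a path, some subpath meets $m$ of them in non-empty sets with pairwise disjoint spans.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. If no $m$ spans are pairwise disjoint, then some vertex $x$ lies in at least $n/m$ spans. All but at most one of the corresponding sets have vertices on both sides of $x$. Apply induction to one side.
\end{proof}

\subsection{Two ways to find a wheel}

The two lemmas of this subsection bound the chromatic number of a set in which enough linkages close.

\begin{lemma}\label{labels}
Let $C\subseteq V(G)$, give each $v\in C$ a non-empty set $L(v)$ of labels, and write $L(X)=\bigcup_{v\in X}L(v)$. Suppose that
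\begin{enumerate}[(1)]
\item for each label $t$, some vertex $z_t$ of $G$ is adjacent to every vertex with label $t$;
\item $|L(N[v]\cap C)|\le\ell$ for each $v\in C$; and
\item a short linkage in $C$ with no one-vertex path closes whenever each end has a label that no other vertex of the linkage has.
\end{enumerate}
Then $\chi(C)$ is bounded.
\end{lemma}

\begin{proof}
A \emph{$t$-path} is an induced path in $C$ together with a \emph{chosen} label for each end, subject to two conditions. Each chosen label differs from $t$ and belongs to that end and to no other vertex of the path. Moreover, the path either has two vertices, one with label $t$, or has three vertices, the middle one with label $t$.

Consider a family of $t$-paths whose chosen labels are all different. Put $P\to P'$ if a chosen label of $P'$ lies in $L(N[P]\cap C)$. Out-degrees are at most $3\ell$. In an independent subfamily, no end of one path touches another path, so the only edges between paths join middle vertices. These vertices lie in $N(z_t)$, which is $\tau$-colourable. A large family therefore yields a linkage that closes by (3) and contains $k$ neighbours of $z_t$, which is impossible. Taking a maximal family, we obtain a set $S(t)$ of bounded size, with $t\notin S(t)$, that contains a chosen label of every $t$-path.

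Colour the labels with boundedly many colours so that no label in $S(t)$ has the colour of $t$. Fix a colour and discard all other labels. There is now no $t$-path for any $t$. By (1), it suffices to bound $\chi(C')$ for a set $C'\subseteq C$ on which the sets $L(v)$ have a common positive size and differ for adjacent vertices.

Let $uv$ be an edge of $C'$. Then $|L(u)\setminus L(v)|=|L(v)\setminus L(u)|=1$, as otherwise $uv$ gives a $t$-path for some $t\in L(u)\setminus L(v)$. If $xuv$ is an induced path of $C'$, then $L(x)\setminus L(u)=L(v)\setminus L(u)$, as otherwise it gives a $t$-path for $t\in L(u)$. Hence $L(N[u]\cap C')\subseteq L(N[v]\cap C')$. So each component of $C'$ uses at most $\ell$ labels, and $\chi(C')\le\ell\tau$.
\end{proof}

\begin{lemma}\label{bundles}
For every $s$ there is an $h=h(k,\tau,s)$ with the following property. Consider a family of $h$-element vertex sets, called bundles, and a set $C$ in which every vertex $v$ is complete to some bundle $B(v)$. Suppose that the following holds.
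\begin{itemize}
\item[$(*)$] Let $P$ be a short linkage in $C$, and for each end $e$ let $S_e$ be an $s$-element subset of a bundle. If the sets $S_e$ are pairwise anticomplete and disjoint from $P$, and $e$ is the unique neighbour in $P$ of each vertex of $S_e$, then some hole contains $P$ and meets every $S_e$.
\end{itemize}
Then $\chi(C)$ is bounded.
\end{lemma}

\begin{proof}
Let $\|S\|$ be the largest number of vertices of $S$ in one bundle. There are $n$ and $s_1$, depending only on $k,\tau,s$, such that:

\medskip\noindent(0) \emph{There are no vertices $v_1,\dots,v_n\in C$ and sets $S_i\subseteq N(v_i)\setminus\bigcup_{j\ne i}N[v_j]$ with $\|S_i\|\ge s_1$ for which some vertex is adjacent to all $v_i$, or complete to all $S_i$.}

\smallskip Choose $n$ large and then $s_1$ large. By Ramsey's theorem and its bipartite version, we can shrink each $S_i$ to a stable set of $2s$ vertices of a bundle so that any two of these sets are complete or anticomplete to each other. As cliques have bounded size, Ramsey's theorem gives $k$ indices for which the $v_i$ are pairwise non-adjacent and the $S_i$ are pairwise anticomplete. Apply $(*)$ to these one-vertex paths and the halves of their sets $S_i$. This gives a $k$-wheel, proving (0).

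\medskip Put $s_2=ns_1$, $s_3=(3k+2ks)s_2+s$ and $h=ns_3$. For $y\in V(G)$ and $i\in\{1,2\}$, let
\[
D_i(y)=\{v\in C:\|N(v)\cap N(y)\|\ge s_i\}.
\]
Call a subset of $C$ \emph{small} if boundedly many closed neighbourhoods cover it.

\medskip\noindent(1) \emph{$D_1(y)$ is small for every $y\in V(G)$.}

\smallskip For $v\in D_1(y)$, choose a set $S(v)\subseteq N(v)\cap N(y)$ of $s_1$ vertices of a bundle. By Theorem~\ref{pq}, it suffices to rule out, for some large bounded $p$, a set of $p$ vertices of $D_1(y)$ with fewer than $q$ in each closed neighbourhood. On such a set, put $v\to v'$ if $S(v)$ meets $N[v']$. Out-degrees are at most $qs_1$, and $n$ independent vertices contradict (0).

\medskip\noindent(2) \emph{The union of the sets $D_2(u)$ over $u\in N[z]\cap C$ is small for every $z\in V(G)$.}

\smallskip By (1) we may ignore $u=z$. For $v$ in the remaining union, choose $u(v)\in N(z)\cap C$ and a set $S(v)\subseteq N(v)\cap N(u(v))$ of $s_2$ vertices of a bundle. Again consider $p$ such vertices with fewer than $q$ in each closed neighbourhood. By (1), the number of them in any set $D_1(y)$ is bounded independently of $p$. For large $p$ they therefore include $v_1,\dots,v_n$ with $v_i\notin D_1(u(v_j))$ for $i\ne j$. Then $N[u(v_j)]$ contains at most $s_1$ vertices of $S(v_i)$, so the vertices $u(v_i)$ contradict (0).

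\medskip A \emph{cluster} is the set of all vertices of $C$ complete to a given set of $s_3$ vertices of a bundle. The clusters cover $C$.

\medskip\noindent(3) \emph{Every small set is covered by boundedly many clusters.}

\smallskip It is enough to cover $N(z)\cap C$. Apply Theorem~\ref{pq} to the clusters, and consider $p$ vertices of this set with fewer than $q$ in each cluster. Put $v\to v'$ if $v'$ has at least $s_3$ neighbours in $B(v)$. Out-degrees are at most $q\binom h{s_3}$. For large $p$ there are $n$ independent vertices, and they contradict (0) because $h=ns_3$.

\medskip Now cover $C$ by as few clusters $Q_t$ as possible, and let $S_t$ be the $s_3$-element set defining $Q_t$. If $u\in Q_t$ then $Q_t\subseteq D_2(u)$. By (2), (3) and minimality, each closed neighbourhood meets boundedly many $Q_t$. Hence so does each small set.

Put $t\to t'$ if some $y\in Q_t\cup S_t$ has at least $s_2$ neighbours in $S_{t'}$. In that case $Q_{t'}\subseteq D_2(y)$. Since $Q_t$ lies in a neighbourhood, (1) and (2) show that out-degrees are bounded. So it suffices to bound the chromatic number of $C'=\bigcup_{t\in T}Q_t$ for an independent set $T$. These clusters are disjoint. Give the vertices of $Q_t$ the single label $t$.

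Conditions (1) and (2) of Lemma~\ref{labels} hold for $C'$. Given a linkage as in condition (3), treat its ends in turn. For an end $e\in Q_t$, choose a set of $s$ vertices of $S_t$ anticomplete to the other vertices of the linkage and to the sets already chosen. This is possible because at most $3k+2ks$ vertices have to be avoided, and each touches at most $s_2$ vertices of $S_t$. The linkage closes by $(*)$, so Lemma~\ref{labels} completes the proof.
\end{proof}

\subsection{Cells}

Next we study sets in which a linkage closes once its ends have been led into distinct ``cells''. Fix $\ell\ge1$. Choose $\lambda$ so that $\lambda/(4\ell^2)$ is at least the number given by Lemma~\ref{spans} for $d=2\ell$ and $m=42k\ell$, and put
\[
w=w(k,\ell)=3k+2k(\lambda+4).
\]
An \emph{$\ell$-system} with constant $c\ge1$ consists of disjoint sets $C,A\subseteq V(G)$, a partition of $A$ into pairwise anticomplete \emph{cells}, and for each $v\in C$ a subset of $N(v)\cap A$, the \emph{feet} of $v$, such that:
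\begin{enumerate}[(S1)]
\item $A$ is bipartite, each vertex of $C$ touches at least one and at most $\ell$ cells, and the vertices of $C$ touching any one cell induce a $c$-colourable graph.
\item Each vertex of $C$ has at most $c$ feet.
\item For every $W\subseteq C\cup A$ with $|W|\le w$, the vertices of each cell can be linearly ordered so that two things hold. First, if $v\in W\cap C$ touches a cell, then its first neighbour there is a foot of $v$. Second, a linkage $P\subseteq W$ closes whenever its ends can be assigned distinct cells, disjoint from $W$, so that in the cell of each end $e$ the first vertex touching $P$ has $e$ as its unique neighbour in $P$.
\end{enumerate}
Fix such a system. Bounds may depend on $\ell$ and $c$, but $w$ does not depend on $c$. A foot of a set is a foot of one of its vertices.

\emph{Attachments} for a linkage $P$ are connected sets $\Lambda_e$, one for each end $e$, that are pairwise anticomplete and disjoint from $P$, such that exactly one edge joins $\Lambda_e$ to $P$ and this edge is incident with $e$. We denote it by $eb_e$.

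\begin{lemma}\label{accept}
Suppose that a linkage $P$ and its attachments lie in $C\cup A$ and have at most $w$ vertices in total. Let $\mathcal T$ be a set of cells that are anticomplete to $P$ and disjoint from the attachments. Suppose that each attachment touches more than $2k\ell$ cells of $\mathcal T$, and that no vertex of these cells is a foot of two attachments. Then some hole contains $P$ and every $b_e$.
\end{lemma}

\begin{proof}
Take the orders given by (S3) for the union of $P$ and its attachments. List each $\Lambda_e$, starting at $b_e$, so that every initial segment is connected. We grow initial segments $I_e$, starting from $\{b_e\}$. If a cell of $\mathcal T$ touches $\bigcup_e I_e$, its \emph{leader} is its first vertex that does so. A leader is a foot of each of its neighbours in $\bigcup_e I_e$, so it touches just one $I_e$.

We maintain that every leader is adjacent to the last vertex of some $I_e$. This holds initially. It implies that there are at most $2k\ell$ leaders, and hence that $I_e\ne\Lambda_e$ for every $e$. If the last vertex of some $I_e$ is adjacent to no leader, add the next vertex to $I_e$. The property is preserved, since any new leader is adjacent to the new vertex.

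When the process stops, each $I_e$ touches a leader $a_e$, and these leaders lie in distinct cells. Extend $P$ at each end $e$ by a shortest path in $I_e$ from $b_e$ to a neighbour of $a_e$. The resulting linkage closes by (S3).
\end{proof}

A \emph{rod} is an induced path in $C$ with at most $\lambda$ vertices, divided into three consecutive \emph{parts} (left, middle and right), such that for each part there are $14k\ell$ cells touching it and neither of the other two. Two rods are \emph{independent} if they are anticomplete and have no common foot.

\begin{lemma}\label{rods}
A subset of $C$ containing no rod has bounded chromatic number.
\end{lemma}

\begin{proof}
Assign to each vertex a cell that it touches. By (S1), the subset splits into $c$ sets on which this assignment is a proper colouring. If the chromatic number is large, Theorem~\ref{rainbow} gives an induced path on $\lambda$ vertices that touches at least $\lambda$ cells. At least $\lambda/2$ of these cells touch at most $2\ell$ vertices of the path. Among them we can greedily choose at least $\lambda/(4\ell^2)$ that touch disjoint sets of vertices. Lemma~\ref{spans} now gives a rod.
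\end{proof}

A \emph{leg} is a connected subset of $C\cup A$ together with one of its vertices, the \emph{root}, and a rod, such that the set contains the middle of the rod and at most four vertices outside the rod.

\begin{lemma}\label{legs}
\leavevmode
\begin{enumerate}[(a)]
\item If a short linkage $P$ in $C$ has attachments that are legs, and no two of their rods have a common foot, then some hole contains $P$ and every $b_e$.
\item For each $s_0$ there is a bounded $h$ with the following property. Let $C'\subseteq C$ and $C'\subseteq U\subseteq C\cup A$. Suppose that for each $v\in C'$ there are $h$ legs in $U$ whose roots are distinct neighbours of $v$ and whose rods are pairwise independent, such that each vertex of $U$ touches at most $s_0$ of these legs once their roots are deleted. Then $\chi(C')$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At most $11k$ vertices lie in $P$, or in a leg but outside its rod. Apply Lemma~\ref{accept} to the cells touched by none of them. Each leg touches at least $3k\ell$ of these cells.

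(b) We apply Lemma~\ref{bundles} with $s$ large in terms of $k,w,c,s_0$. The bundles are the sets of roots, and we fix one family of legs for each bundle. Given $P$ and sets $S_e$ as in $(*)$, choose $b_e\in S_e$ uniformly and independently, and let $\Lambda_e$ be its leg. Condition on the choices at the other ends. Then $\Lambda_e\setminus\{b_e\}$ touches $P$ or another chosen leg with probability at most $ws_0/s$, and its rod shares a foot with another chosen rod with probability at most $wc/s$. For large $s$, some choice avoids all these events, and (a) gives $(*)$.
\end{proof}

\begin{lemma}\label{sparse}
There is a set $C^*\subseteq C$ such that $\chi(C\setminus C^*)$ is bounded and, for each $v\in C^*$, boundedly many pairwise independent rods of $C^*$ lie within distance four of $v$ in $G[C^*]$.
\end{lemma}

\begin{proof}
For $v\in D\subseteq C$, say that $v$ \emph{$j$-reaches} a rod in $D$ if the rod lies in $D$ and some path of $D$ from $v$ to its middle has length at most $j$ and at most four vertices outside the rod. Let $\mu_j(v,D)$ be the largest number of pairwise independent rods that $v$ $j$-reaches in $D$.

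We first show that $\mu_1(v,C)$ is bounded. Suppose that $v$ has neighbours in the middles of many pairwise independent rods. Each rod touches at most $\ell\lambda$ cells. By the sunflower lemma and the pigeonhole principle, we can choose $k$ of the rods so that any cell touching two of them touches the same parts of all $k$. Let $P$ consist of one neighbour of $v$ in each middle, and take the two remaining pieces of each rod as attachments. Let $\mathcal T$ consist of the cells that touch one of these rods in just its left part or just its right part. Lemma~\ref{accept} gives a hole with $k$ neighbours of $v$, a contradiction.

Put $C_1=C$. Suppose that $j\ge2$ and that $\mu_{j-1}(y,C_{j-1})\le s_0$ for all $y\in C_{j-1}$, where $s_0$ is bounded. Take $h$ from Lemma~\ref{legs}(b), and let $C'$ be the set of $v\in C_{j-1}$ with $\mu_j(v,C_{j-1})>s_0h$. For such a $v$, take $s_0h$ of the corresponding rods that do not contain $v$. For each of them, its middle and its path from $v$, with $v$ deleted, form a leg rooted at the second vertex of the path.

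If $y\in C_{j-1}$ is the root of such a leg or touches one of its other vertices, then $y$ $(j-1)$-reaches its rod. So each $y$ does this for at most $s_0$ legs. In particular, $h$ of the legs have distinct roots, and Lemma~\ref{legs}(b) with $U=C_{j-1}$ bounds $\chi(C')$. Put $C_j=C_{j-1}\setminus C'$. Then $\mu_j(v,C_j)\le s_0h$ for all $v\in C_j$. Finally, take $C^*=C_{\lambda+4}$.
\end{proof}

A system is \emph{full} if for each $v\in C$, all neighbours of $v$ in $A$ are feet of $v$.

\begin{lemma}\label{full}
In a full $\ell$-system, $\chi(C)$ is bounded.
\end{lemma}

\begin{proof}
Take $C^*$ from Lemma~\ref{sparse}, and a maximal family $\mathcal R$ of pairwise independent rods in $C^*$. Assign each vertex of $C^*$ that touches a rod of $\mathcal R$ to one such rod. Each class is $\lambda\tau$-colourable, and by Lemma~\ref{sparse} it touches boundedly many other classes. So these vertices have bounded chromatic number. By Lemma~\ref{rods}, so do the vertices of $C^*$ that neither touch nor share a foot with a rod of $\mathcal R$. Let $C_0$ be the rest of $C^*$.

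The feet of the rods of $\mathcal R$ split into boundedly many stable sets, each containing at most one foot of each rod. It suffices to bound the chromatic number of $C_Z=C_0\cap N(Z)$ for one such set $Z$. For $z\in Z$, let $\Lambda_z$ be the leg consisting of $z$ and its rod. These legs are pairwise anticomplete, as the system is full. For $v\in C_Z$ let $L(v)=N(v)\cap Z$, a set of size at most $c$.

If $v\in C_Z$ and $|L(N(v)\cap C_Z)|\ge ch$, then $v$ has $h$ distinct neighbours $u\in C_Z$ with distinct labels $z\in L(u)$. They are the roots of legs $\{u\}\cup\Lambda_z$. For a suitable $h$, Lemma~\ref{legs}(b), with $s_0=c$ and $U=C_Z\cup\bigcup_z\Lambda_z$, bounds the chromatic number of the set of such vertices $v$. The remaining vertices of $C_Z$ satisfy the hypotheses of Lemma~\ref{labels}: condition (3) follows from Lemma~\ref{legs}(a), with legs $\Lambda_z$ as attachments.
\end{proof}

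\begin{lemma}\label{simple}
Let $C$, $A$ and pairwise anticomplete cells be as in \textup{(S1)}. Suppose that a linkage $P\subseteq C\cup A$ with at most $w$ vertices closes whenever its ends can be assigned distinct cells, disjoint from $P$, so that the cell of each end $e$ has a vertex whose unique neighbour in $P$ is $e$. Then $\chi(C)$ is bounded.
\end{lemma}

\begin{proof}
Order each cell arbitrarily, and let the feet of $v$ be its first neighbours in the cells that it touches. This is an $\ell$-system, with constant $\max\{c,\ell\}$. Take $C^*$ from Lemma~\ref{sparse}, and a smallest set $Z\subseteq C^*\cup A$ that touches every rod of $C^*$. By Lemma~\ref{rods}, $\chi(C^*\setminus N[Z])$ is bounded.

Let $Z_0\subseteq Z$. By minimality, at least $|Z_0|$ vertices of $C^*\cup A$ are needed to touch all rods of $C^*$ that are anticomplete to $Z\setminus Z_0$. If $Z_0$ is large, Theorem~\ref{pq} gives many of these rods such that each vertex of $C^*\cup A$ touches fewer than $q$ of them. Each has boundedly many vertices and feet, so it is independent of all but boundedly many of the others. Consequently:
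\begin{itemize}
\item[$(\dagger)$] For each $h$, every sufficiently large $Z_0\subseteq Z$ contains distinct vertices $z_1,\dots,z_h$ for which there are pairwise independent rods $R_1,\dots,R_h$ in $C^*$ such that $z_i$ touches $R_i$ and no vertex of $C^*\cup A$ touches $q$ of these rods.
\end{itemize}
Here $q$ does not depend on $h$.

By $(\dagger)$ and Lemma~\ref{sparse}, each ball of radius three in $G[C^*]$ contains boundedly many vertices of $Z$. Assigning vertices to members of $Z\cap C^*$ that they touch, we see that $C^*\cap N[Z\cap C^*]$ has bounded chromatic number. Next, $(\dagger)$ and Lemma~\ref{legs}(b), applied to the legs $\{z_i\}\cup R_i$, give a bounded $m$ such that the vertices of $C^*$ with more than $m$ neighbours in $Z\cap A$ have bounded chromatic number.

Every remaining vertex of $C^*$ has between $1$ and $m$ neighbours in $Z\cap A$. Restrict the cells to $Z\cap A$. The hypothesis of the lemma still holds, so these vertices and cells form a full $\ell$-system, and Lemma~\ref{full} applies.
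\end{proof}

\subsection{Balls of bounded chromatic number}

We now produce linkages that close. The first lemma holds in every graph.

\begin{lemma}\label{link}
For all $n,D\ge1$ there is a $\rho\ge1$ such that, if $\chi(G)>2^n\chi^\rho(G)$, then there are sets $Y,X\subseteq V(G)$ with the following properties.
\begin{enumerate}[(1)]
\item $Y$ is connected and $\chi(Y)\ge2^{-n}\chi(G)$.
\item Every vertex of $X$ is at distance $D+1$ from $Y$, and every vertex of $Y$ is at distance $D+1$ from $X$.
\item Any $n$ pairwise anticomplete induced paths with interiors in $N^D[Y]$, whose $2n$ ends lie in $X$ and are pairwise at distance more than $\rho$, lie in a common hole.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D'=D+3$. If $n=1$, let $\rho'=0$ and let $Y'$ be a component of $G$ of largest chromatic number. Otherwise, take $\rho',Y',X'$ by induction for $n-1$ and $D'$. Put $\rho=\rho'+10D'+2$.

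The set $E=N^{D'-1}[Y']$ is connected. Let $\pi$ be the distance in $G[E]$ from a fixed vertex $x$. There is a connected set $Y\subseteq Y'$ with $\chi(Y)\ge\chi(Y')/2$ on which $\pi$ takes a single value $d$. As $\chi(Y)>\chi^\rho(G)$, we have $d>\rho$. A path of length less than $D'$ starting in $Y$ stays in $E$. Hence for $j\le D'$, every $v\in E$ with $\pi(v)\le d-j$ is at distance at least $j$ from $Y$ in $G$. Let $X$ consist of the vertices $v\in E$ at distance $D+1$ from $Y$ with $\pi(v)=d-D-1$. Then (1) and (2) hold.

Take paths as in (3). The set $Z=\{v\in E:\pi(v)\le d-D'\}$ is connected and anticomplete to them. For each end $e$, form a walk $T_e$ by following a shortest path of $G[E]$ towards $x$ until $\pi=d-3D'$. If $n>1$, continue along a shortest path to $Y'$, and then along a path of length $D'+1$ to a vertex $e'\in X'$. All vertices of this continuation lie in $Z$ except the last two, which are at distance $D'$ and $D'+1$ from $Y'$.

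So every vertex of $T_e$ other than $e$ is at distance at least $D+2$ from $Y$, and is anticomplete to the interiors of the paths. Each walk meets $Z$ and has length at most $5D'$. In particular, no vertex touches two walks.

Let $Q$ be a shortest path in $Z$ that touches two walks $T_e$ and $T_f$, where for $n>1$ we require $e$ and $f$ to be ends of different paths. By minimality, $Q$ touches no third walk. Join $e$ to $f$ by an induced path in $T_e\cup Q\cup T_f$. If $n=1$, this completes the hole. If $n>1$, we may avoid $e'$ and $f'$, because they do not touch $E$. Extend every other end $g$ by an induced path in $T_g$ from $g$ to $g'$. This gives $n-1$ paths to which (3) applies for $Y'$ and $X'$.
\end{proof}

\begin{lemma}\label{hole}
Let $n\ge2$ and suppose that $\chi^{\delta+2}(G)\le\tau$. Every $Y\subseteq V(G)$ with $\chi(Y)>2n\tau$ contains a hole with $n$ vertices that are pairwise at distance more than $\delta$ in $G$.
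\end{lemma}

\begin{proof}
In some component of $Y$, some breadth-first level contains a connected set $W_0$ with $\chi(W_0)>n\tau$. This level is at distance at least two from the root. Choose $v_0$ in the preceding level with a neighbour in $W_0$.

We build an induced path $v_0v_1\dots$ and connected sets $W_0\supset W_1\supset\cdots$ such that $v_i\in N(W_i)$ and $W_i$ is anticomplete to $v_0,\dots,v_{i-1}$. Call $v_i$ a \emph{centre} if it is at distance more than $\delta$ from all earlier centres. Let $U_i$ be the union of the balls of radius $\delta+2$ around the centres among $v_0,\dots,v_i$. Since $N(v_i)\subseteq U_i$, some component $W_{i+1}$ of $W_i\setminus N(v_i)$ has $\chi(W_{i+1}\setminus U_i)=\chi(W_i\setminus U_i)$. Choose $v_{i+1}\in N(v_i)\cap W_i$ with a neighbour in $W_{i+1}$. Each centre costs at most $\tau$ in chromatic number, so we reach an $i$ for which there are $n$ centres and a vertex $y\in W_i\setminus U_i$.

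A neighbour $a$ of $y$ in the preceding level is anticomplete to $v_0,\dots,v_i$. Complete the hole by a shortest path from $v_i$ to $a$ through $W_i$, and a shortest path from $a$ to $v_0$ through the earlier levels.
\end{proof}

\begin{lemma}\label{large}
There is an $R$, depending only on $k$, such that $\chi(G)$ is bounded if $\chi^R(G)\le\tau$.
\end{lemma}

\begin{proof}
Take $\rho$ from Lemma~\ref{link} for $k$ paths and $D=1$. Put $\delta=2\rho+8$ and $R=\delta+2$. We may assume that $\chi(G)>2^k\tau$, and it suffices to bound $\chi(Y)$, where $Y$ and $X$ are given by that lemma. For each $y\in Y$ fix a path $yy'y''$ with $y''\in X$, and let $A_0=\{y':y\in Y\}$. Note that $A_0\cap Y=\emptyset$ and that $X$ is anticomplete to $Y$.

Choose $\ell_0\ge k$ so that any $\ell_0$ vertices with no clique of size $\tau+1$ include a stable set of size $k$. Put
\[
\ell=\max\{3\ell_0,\,h(k,\tau,2k)\},\qquad w=w(k,\ell),\qquad n=kw(w+4k),
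\]
and take $n'$ from Lemma~\ref{spans} for $d=k$ and $m=3n$. A \emph{track} is an induced path $K$ in $Y$ together with $3n$ vertices of $Y$, its \emph{exits}, such that
\begin{itemize}
\item $K$ is covered by $n'$ balls of radius $\delta$, so that $\chi(N^2[K])\le n'\tau$;
\item every vertex of $G$ has fewer than $k$ neighbours in $K$; and
\item the exits $y$ are pairwise at distance more than $\delta$, and the sets $N(y')\cap K$ are non-empty and have pairwise disjoint spans. We call these the spans of the exits.
\end{itemize}
Divide each track into a left, a middle and a right part, each containing $n$ of these spans.

A subset of $Y$ with large chromatic number contains a track. Indeed, by Lemma~\ref{hole} it contains an induced subpath of a hole with $n'$ vertices pairwise at distance more than $\delta$. A minimal such subpath is covered by $n'$ balls of radius $\delta$. Apply Lemma~\ref{spans} to its intersections with $N(y')$ for these $n'$ vertices $y$.

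Take a maximal family of pairwise anticomplete tracks such that no vertex of $A_0$ touches two of them. From now on, tracks are members of this family, and $M$ is their union.

\medskip\noindent(1) \emph{Let $P\subseteq N[Y]$ be a linkage with at most $w+2k$ vertices. For each end $e$, let $Q_e$ be a subpath of a track containing the spans of $w+4k$ specified exits. Suppose that the $Q_e$ are pairwise anticomplete and disjoint from $P$, and that $e$ is the unique vertex of $P$ touching $Q_e$. Then some hole contains $P$ and continues from each $e$ along $Q_e$ to one of the specified spans.}

\smallskip Each vertex is within distance $\rho+4$ of at most one exit of a given track. So we can greedily choose specified exits $y_e$ at distance more than $\rho+4$ from $P$ and from each other. Extend $P$ at $e$ by a shortest path through $Q_e$ to $y_e'$, followed by $y_e''$. All neighbours of $y_e'$ in $M$ lie in $Q_e$, so the result is a linkage. It closes by Lemma~\ref{link}.

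\medskip\noindent(2) \emph{Choose at most one subpath of each track, containing its middle. If each vertex of a set $C\subseteq N[Y]\setminus M$ touches at least one and at most $\ell$ of these subpaths, then $\chi(C)$ is bounded.}

\smallskip Take the subpaths as cells, and all neighbours in them as feet. Then (S1) and (S2) hold with a bounded constant. Let $W$ be as in (S3). The set $W\cap C$ has fewer than $kw$ neighbours in each cell, so each cell has a subpath $Q$ that contains $w+4k$ spans and is anticomplete to $W\cap C$. Order the cell by distance from $Q$. Now (S3) follows from (1), where $Q_e$ is the smallest subpath containing $Q$ and the first vertex that touches $P$. So Lemma~\ref{full} applies.

\medskip\noindent(3) \emph{$\chi(N(M)\cap N[Y])$ is bounded.}

\smallskip No vertex has neighbours in $k$ middles. Otherwise we apply (1) to $k$ such neighbours, using the two remaining pieces of each track, and obtain a $k$-wheel. So (2) deals with the vertices that touch a middle. It also deals with those that touch no middle and exactly one left part. By symmetry, it remains to consider the set $C$ of vertices of $N(M)\cap N[Y]$ that touch no middle and at least two left parts.

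For each track $K$ we keep a possibly empty final segment $S_K$ of its left part, which we direct towards the middle. Initially $S_K$ is the whole left part, and all tracks and all vertices of $C$ are \emph{live}. We maintain that each live vertex touches the segments of at least two live tracks.

While live vertices remain, we do the following. Shorten the segments of the live tracks as far as this condition allows. For each live $K$ with $S_K\ne\emptyset$, there is then a live vertex $u_K$ whose unique neighbour in $S_K$ is the first vertex of $S_K$, and which touches the segment of exactly one other live track $g(K)$. The map $g$ has a cycle. \emph{Freeze} the tracks $K$ of this cycle, together with $S_K$, $u_K$ and $g(K)$. These tracks, and all vertices touching their segments, cease to be live.

At the end, every vertex of $C$ touches a frozen segment. The map $g$ permutes the frozen tracks and has no fixed point. Also, $u_K$ touches no frozen segment other than $S_K$ and $S_{g(K)}$, because it was live when chosen and segments only shrink.

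Suppose that $v\in C$ touches $3\ell_0$ frozen segments $S_K$. Each pair $\{K,g(K)\}$ meets at most two others. So for $k$ of these tracks, the pairs are disjoint and the vertices $u_K$ are pairwise non-adjacent. Apply (1) to these one-vertex paths, using $S_K$ and $S_{g(K)}$ followed by their middles, and specifying exits of the middles. The hole contains all of each $S_K$, and so $k$ neighbours of $v$, a contradiction. Thus (2) applies to $C$, proving (3).

\medskip By maximality, the vertices of $Y$ that touch neither $M$ nor $A_0\cap N(M)$ have bounded chromatic number. By (3), the set $A_0\cap N(M)$ splits into boundedly many stable sets. It therefore remains to bound the chromatic number of $C=(Y\cap N(A))\setminus N[M]$ for one such stable set $A$.

Take the sets $A\cap N(K)$, for tracks $K$, as cells. A linkage as in the hypothesis of Lemma~\ref{simple} closes: extend each end into its cell and apply (1), with whole tracks as the $Q_e$. In the same way, $(*)$ holds with $s=2k$ if the bundles are the sets of $h(k,\tau,2k)$ vertices from distinct cells. So Lemma~\ref{bundles} bounds the chromatic number of the vertices of $C$ that touch more than $\ell$ cells, and Lemma~\ref{simple} bounds that of the others.
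\end{proof}

\begin{lemma}\label{reduce}
Let $\rho\ge3$, and let $f$ be a non-decreasing function such that $\chi(H)\le f(\chi^\rho(H))$ for every graph $H$ with no induced $k$-wheel. If $\chi^{\rho-1}(G)\le\tau$, then $\chi(G)$ is bounded in terms of $k,\tau,\rho$ and $f$.
\end{lemma}

\begin{proof}
Let $G_0=G$. For $j=1,\dots,k$, let $G_j$ consist of the vertices at distance exactly $\rho$ in $G_{j-1}$ from a vertex $x_j$, chosen to maximise $\chi(G_j)$. Then $\chi(G_{j-1})\le f(\chi(G_j)+\tau)$. So we may assume that no $G_j$ is empty, and it suffices to bound $\chi(G_k)$. For $y\in G_k$, let $Q_j(y)$ be a shortest path from $y$ to $x_j$ in $G_{j-1}$, and let $p_j(y)$ be its second vertex. Its later vertices are anticomplete to $G_j$.

For $v\in G_k$, let $Y_v$ be the set of vertices at distance exactly $\rho$ from $v$ in $G_k$. Let $C$ be the set of $v$ with $\chi(Y_v)>m\tau$, where $m$ is a large bounded number. Then $\chi(G_k\setminus C)\le f(m\tau+\tau)$.

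Let $v\in C$. For each $y\in Y_v$, fix a shortest path from $v$ to $y$ in $G_k$, with second vertex $b(y)$. Let $R(y)$ consist of its vertices after $b(y)$, together with $p_1(y),\dots,p_k(y)$. A vertex touching $R(y)$ is within distance $\rho-1$ of $y$, so no $m$ vertices touch all the sets $R(y)$. By Theorem~\ref{pq}, for any given $h$ we can choose $m$ so that there are $qh$ vertices $y$ for which no vertex touches $q$ of the sets $R(y)$. As $b(y)$ touches $R(y)$, we may keep $h$ of them with distinct $b(y)$. These vertices $b(y)$ form a bundle. We fix the associated vertices $y$ and sets $R(y)$ for each bundle.

It remains to verify $(*)$ of Lemma~\ref{bundles} when $s$ is large in terms of $k,\rho,q$. Let $P_1,\dots,P_k$ be the paths of $P$, and give index $j$ to the last end of $P_j$ and to the first end of $P_{j+1}$, cyclically. For an end $e$ of index $j$, choose $b_e\in S_e$ uniformly and independently. Let $y_e$ and $R_e$ be the associated vertex and set, and put $\Lambda_e=\{b_e\}\cup R_e\cup Q_j(y_e)$.

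A given vertex touches $R_e$ with probability less than $q/s$. So for some choice, no $R_e$ touches $P$ or the set $\Lambda_{e'}$ of another end $e'$. Then sets $\Lambda_e$ with different indices are anticomplete, and $eb_e$ is the only edge from $\Lambda_e$ to $P$. The two sets of index $j$ are connected and both contain $x_j$. Joining their vertices $b_e$ by an induced path in their union, for each $j$, gives the required hole.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{control}]
Lemma~\ref{large} gives the theorem with radius $R$ in place of $2$. Apply Lemma~\ref{reduce} for $\rho=R,R-1,\dots,3$.
\end{proof}

\subsection{Burling graphs}\label{last}

We recall Burling's construction as presented in~\cite{ABD}. Each $B_r$ has a stable set of \emph{marked} vertices. The graph $B_1$ is one marked vertex, and $B_2$ is an edge with one marked end. For $r\ge2$, we obtain $B_{r+1}$ from $B_r$ by doing the following for each marked vertex $a$.
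\begin{enumerate}
\item Add a new copy of $B_r$, with its marks.
\item For each marked vertex $v$ of the copy, add an unmarked vertex $b_v$ with the same neighbours as $v$, and a marked vertex $c_v$ adjacent to $b_v$.
\item Join all these vertices $v$ and $c_v$ to the neighbours of $a$, and delete $a$.
\end{enumerate}
For $r\ge2$ these are the graphs of the grafts that Davies~\cite{Davies} shows to have no induced wheel.

An \emph{independent multicover of length $m$} of a set $C$ consists of vertices $x_1,\dots,x_m$ and sets $N_1,\dots,N_m$, all disjoint from each other and from $C$, such that for each $i$ every vertex of $C$ has a neighbour in $N_i$, and $x_i$ is complete to $N_i$ and anticomplete to $C$ and to $\{x_j\}\cup N_j$ for $j\ne i$. We use the following two results.

\begin{theorem}[{\cite[Theorem~2.9 and Lemma~2.11]{ABD}}]\label{abd}
Let $\mathcal G$ be a hereditary class with bounded clique number that excludes some $B_r$. Suppose that $\chi(G)$ is bounded by a function of $\chi^2(G)$ for $G\in\mathcal G$.
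\begin{enumerate}[(a)]
\item For each $t$, every $G\in\mathcal G$ with sufficiently large chromatic number contains an induced $1$-subdivision of $K_{t,t}$.
\item For all $m,d,\tau$, every $G\in\mathcal G$ with $\chi^1(G)\le\tau$ and sufficiently large chromatic number has an independent multicover of length $m$ of a set $C$ with $\chi(C)>d$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $G$ has no induced $k$-wheel, $K_{\kappa+1}$ or $B_r$, and that $\chi(G)$ is very large. By induction on $\kappa$, we may assume that $\chi^1(G)$ is bounded. Put $h=4k^2+2k$. Choose $n$ large in terms of $k$ and $\kappa$, then $t$ larger, and then $m$ larger still. By Theorems~\ref{control} and~\ref{abd}, there is an independent multicover of length $m$ of an induced $1$-subdivision $F$ of $K_{t,t}$. Let $V_1,V_2$ be the sides of $K_{t,t}$, and let $s(y,z)$ be the vertex subdividing $yz$.

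\medskip\noindent(1) \emph{There is an $i$ such that for each $y\in V_1$, some vertex $a(y)\in N_i$ has at least $h$ neighbours in $N_F(y)$.}

\smallskip Otherwise one vertex $y$ fails for at least $m/t$ indices $i$. For each such $i$ and each $u\in N_F(y)$, choose a neighbour $p_i(u)\in N_i$ of $u$. Each $p_i(u)$ has fewer than $h$ neighbours in $N_F(y)$. So there is a set $U\subseteq N_F(y)$ of size $n$ such that each $u\in U$ is the unique neighbour of $p_i(u)$ in $U$.

By the pigeonhole principle and Ramsey's theorem, we may assume that $U$ is the same for the indices $1,\dots,k+\kappa$, and that for $i<j$ among them the adjacency of $p_i(u)$ and $p_j(u')$ depends only on $(u,u')$. Write $u\to u'$ when they are adjacent. A loop, or a transitive tournament on $\kappa+1$ vertices, would give a clique of size $\kappa+1$ in $G$. So by Ramsey's theorem there are $u_1,\dots,u_k\in U$ spanning no arc.

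Join $u_j$ to $u_{j+1}$, cyclically, through $p_j(u_j)$, $x_j$ and $p_j(u_{j+1})$, omitting $x_j$ if the other two are adjacent. This gives a hole with $k$ neighbours of $y$, proving (1).

\medskip Every cycle of $F$ is a hole. Hence a vertex $a\notin F$ has fewer than $k$ neighbours in each of $V_1$ and $V_2$, and the edges $yz$ with $s(y,z)\in N(a)$ contain no matching of size $k$. So there is a set $Z(a)\subseteq V_1\cup V_2$ of size at most $4k$ that contains the neighbours of $a$ in $V_1\cup V_2$ and an end of each such edge. As $h>4k$, we have $y\in Z(a(y))$.

Since $t$ is large, there are $y_1,\dots,y_k\in V_1$ such that $y_j\notin Z(a(y_l))$ for $j\ne l$, and such that the vertices $a(y_j)$, which are then distinct, are pairwise non-adjacent. Let $Z=\bigcup_jZ(a(y_j))$. By the choice of $h$, there are $2k$ distinct vertices $z_j,z_j'\in V_2\setminus Z$ such that $a(y_j)$ is adjacent to $s(y_j,z_j)$ and $s(y_j,z_j')$. Choose distinct $y_1',\dots,y_k'\in V_1\setminus Z$. The paths
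\[
z_j,\ s(y_j,z_j),\ a(y_j),\ s(y_j,z_j'),\ z_j',\ s(y_j',z_j'),\ y_j',\ s(y_j',z_{j+1}),\ z_{j+1},
\]
with indices modulo $k$, form a hole. It contains $k$ neighbours of $x_i$, a contradiction.
\end{proof}

Corollary~\ref{char} is immediate from Theorem~\ref{main} and Davies's theorem, and Corollary~\ref{chords} follows from Corollary~\ref{fan}.

\begin{proof}[Proof of Corollary~\ref{fan}]
Every $(k+2)$-wheel contains an induced $k$-fan. By Theorem~\ref{main}, it therefore suffices to find an induced $k$-fan in a Burling graph. We show by induction on $j$ that some $B_r$ has an induced path $P$ whose only marked vertex is an end $v$, and a marked vertex $z\notin P$ with at least $j$ neighbours in $P$. For $j=0$, take the two marked vertices of $B_3$.

Given $P,v,z$, place them in the copy of $B_r$ that replaces a marked vertex $a$ when $B_{r+1}$ is formed. Let $y$ be a neighbour of $a$. Then $P$ followed by $y$ and $c_v$ is an induced path of $B_{r+1}$ with at least $j+1$ neighbours of $z$. Now place this path and $z$ in one of the new copies of $B_{r+1}$ in $B_{r+2}$, and replace $v$ by the unmarked vertex added there with the same neighbours in the copy. This completes the induction.
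\end{proof}

The proof gives very large bounds, and we have made no attempt to optimise them. In particular, it does not decide whether graphs with no induced $k$-fan have chromatic number polynomial in their clique number.

\end{document}
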